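\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Gw}{G_{\mathrm{word}}}
\newcommand{\Gt}{G_{\mathrm{tame}}}

\begin{document}

\title{A family of non-quasi-isometry results}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Higher dimensional Thompson groups $nV$, quasi-isometry, homological filling}
\subjclass{20F65; 20F69; 20E32; 20J06}

\begin{abstract}
We show that the groups $mV$ and $nV$ are quasi-isometric only when $m=n$.
For $n\geq 2$, the number $n$ is read off from the first dimension in which
cycles of polynomial size fail to have fillings of polynomial size.
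\end{abstract}

\maketitle

\section{Introduction}

In \cite{Brin}, Brin defines a group $nV$ of homeomorphisms of the $n$th power of the Cantor set for each $n\in\{1,2,\ldots\}\cup\{\omega\}$. The first of these is Thompson's group $V$. Brin proves that $2V\not\cong V$, and Bleak and Lanoue \cite{BL} prove that no two of the groups are isomorphic, by combining Rubin's Theorem with a calculation of groups of germs.

Dicks and Mart\'inez-P\'erez \cite{DMP} and Matui \cite{Matui} have since classified larger families up to isomorphism, and Matte Bon \cite{MB} has shown that $nV$ does not embed in $mV$ when $n>m$. These results concern homomorphisms, and do not decide whether the groups differ as metric spaces.

The usual invariants do not decide this either. For finite $n$, the groups are all simple \cite{BrinSimple} and of type $F_\infty$ \cite{FMWZ}. Sauer and Schesler \cite{SS} show that $nV$ has property (T) for large $n$, but that property is not invariant under quasi-isometry. The Dehn function of $V$ is polynomial \cite{Guba}, while the word problem of $nV$ is coNP-complete for $n\geq2$ \cite{Birget}, so $V$ can be separated from the others if $\mathrm{NP}\neq\mathrm{coNP}$. We know of no earlier unconditional result separating any two of these finitely generated groups up to quasi-isometry.

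Our invariant is a homology theory made from real chains of polynomial size. It is a variant of the weighted filling functions of Ji and Ramsey \cite{JR}, in which very small errors are allowed. For $2\leq n<\omega$, we show that its first non-zero group for $nV$ is in degree $n-1$. For $V$ it vanishes in all degrees. This last fact is the counterpart of Weis's polynomial filling bounds for Higman--Thompson groups \cite{Weis}, and we prove it only because it comes at no extra cost. Other borrowed ideas are credited where they are used.

Give each countable group a proper invariant metric. For finitely generated groups, coarse equivalence is then the same as quasi-isometry. We prove the following.

\begin{thm}\label{main}
If $m$ and $n$ are distinct elements of $\{1,2,\ldots\}\cup\{\omega\}$, then $mV$ and $nV$ are not coarsely equivalent. In particular, the groups $V,2V,3V,\ldots$ are pairwise non-quasi-isometric.
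\end{thm}

\section{Background Requirements}

We first define the invariant. We then describe two geometries on $nV$: that of the word metric, and one in which certain long ``tame'' steps are free. The proof consists in comparing the two. The letter $C$ denotes a constant which may change from line to line.

\subsection{A homology of polynomial size}

A \emph{$p$-simplex} in a set $Y$ is an ordered $(p+1)$-tuple of its points. An \emph{ordinary chain} is a finite real combination of simplices, and $\|\cdot\|$ is the $\ell^1$-norm. All homology is reduced.

To keep estimates uniform, we work with families. An \emph{index set} is a set $I$ with a function $N:I\to\{2,3,\ldots\}$. A family of numbers $a$ indexed by $I$ is \emph{moderate} if $|a|\leq N^C$ for some $C$. It is \emph{negligible} if $N^Ca$ is bounded for every $C$. We suppress the index, and the words ``bounded'' and ``constant'' always mean independently of it.

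A \emph{space} is a set, or family of sets, with a base point $o$, a notion of \emph{moderate} family of points, and an equivalence relation of \emph{closeness} on such families. The main example is the space $\Gw$ of a finitely generated group $G$. Here $g$ is moderate if its word length $|g|$ is, and $g$ is close to $g'$ if $|g'g^{-1}|$ is bounded. In a product of spaces both notions are taken coordinatewise.

A \emph{chain} in a space $Y$ is a family of ordinary chains of moderate norm, with moderate vertices, in which any two vertices of a simplex are close. These conditions are uniform: for instance, the vertices form a single family, indexed by the pairs (index, vertex). Chains modulo those of negligible norm form a complex. We write $H_j(Y)$ for its homology, and $z\sim z'$ for homologous cycles.

The statement $H_j(Y)=0$ is always meant \emph{for every index set}. By passing to a larger index set, we can therefore fill many cycles at once with uniform bounds. We can then add up the fillings, using any coefficients of moderate $\ell^1$-norm.

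A family of maps is \emph{controlled} if it preserves moderation and closeness. It then acts on homology. If $f$ and $f'$ are controlled and $f(y)$ is always close to $f'(y)$, they act in the same way, by the \emph{prism} homotopy
\[
(y_0,\ldots,y_p)\mapsto\sum_i(-1)^i(fy_0,\ldots,fy_i,f'y_i,\ldots,f'y_p).
\]

\begin{lemma}\label{invariance}
For each $j$, the condition $H_j(\Gw)=0$ is a quasi-isometry invariant of finitely generated groups.
\end{lemma}

\begin{proof}
A quasi-isometry and a quasi-inverse are controlled, and both composites are close to the identity.
\end{proof}

\begin{lemma}\label{additive}
Let $j\geq1$ and suppose $H_i(Y)=0$ for $i<j$. Then the diagonal image of a $j$-cycle $z$ in $Y\times Y$ is homologous to $(z,o)+(o,z)$.
\end{lemma}

\begin{proof}
Use unaugmented chains. Let $\epsilon$ send every vertex to $o$ and vanish in positive degrees. By induction on dimension, choose a filling $s\sigma$ of $\sigma-\epsilon\sigma-s\partial\sigma$ for each face $\sigma$ of $z$ of dimension less than $j$. Put $s=0$ in degree $j$. The chain map $p=1-\partial s-s\partial$ equals $\epsilon$ below degree $j$.

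The Alexander--Whitney map, the shuffle map, and the Eilenberg--Zilber homotopy have bounded norm in each degree. They introduce only vertices whose coordinates come from the given simplex, so they apply to our chains. The Alexander--Whitney image of the diagonal cycle is homologous to its image under $p\otimes p$, which is $pz\otimes o+o\otimes pz$. Since $pz\sim z$, the shuffle map gives the result.
\end{proof}

We call a cycle with this property \emph{additive}. If our spaces are groups, $z$ is additive, and $\alpha,\beta$ are controlled homomorphisms with commuting images, then their pointwise product satisfies
\begin{equation}\label{add}
(\alpha\cdot\beta)z\sim\alpha z+\beta z.
\end{equation}

We often construct a chain map $f$ by \emph{carriers}. Each simplex $\sigma$ is assigned a set containing those assigned to its faces, and $f\sigma$ is chosen inductively as a filling of $f\partial\sigma$ in that set. If a group acts freely on the source and respects the carriers, we choose on orbit representatives, and $f$ is equivariant. Dimensions will be bounded, so polynomial losses in this induction are harmless.

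\subsection{Charts, cells, and the groups $nV$}

Fix a positive integer $n$ and let $X=(\F^{\N})^n$. For an $n$-tuple $w$ of binary words, let $|w|\in\N^n$ be its tuple of lengths, and define $e_w(x)=wx$ by concatenating in each coordinate. A single word is understood to act in the first coordinate.

A \emph{chart} is an injection $f:X\to X$ given by rules $f(wx)=w'x$ on the members of a finite partition of $X$ into rectangles $wX$. It has \emph{depth} at most $D$ if all the words can be taken of length at most $D$. Depth is subadditive under composition, including composites $f^{-1}f'$ when these are defined. There are finitely many charts of each depth.

The group $G=nV$ consists of the surjective charts. It is finitely generated \cite{BrinSimple}. A simplex in $G$ has \emph{scale} $r$ if $g'g^{-1}$ has depth at most $r$ for all its vertices $g,g'$. Bounded scale is the same as bounded diameter in the word metric.

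For $n\geq2$, a chart is \emph{affine} if there are $a,b\in\N^n$ such that
\[
f(wx)=A(w)x\qquad\text{whenever }|w|=a,
\]
where $A$ is an injective $\F$-affine map from tuples of lengths $a$ to tuples of lengths $b$. We call $a$ a \emph{window} for $f$. \emph{For $n=1$ we reserve the word affine for the charts $e_w$.} Let $\Aff$ be the group of affine elements of $G$. The image of an affine chart is an \emph{affine subspace}, and determines the chart up to precomposition with $\Aff$. If membership in an affine subspace depends only on the first $D$ bits of each coordinate, it has an affine chart of depth at most $nD$.

A \emph{cell} is a class $f\Aff$ of charts, which we picture as the set $f(X)$ with an affine structure. To \emph{cut} a cell is to replace it by the cells of $fe_0$ and $fe_1$, for some chart $f$ in the class. For $n\geq2$, this splits the cell according to the value of any non-constant affine function of finitely many bits. A \emph{decomposition} is a finite set of cells partitioning $X$. Write $\cP\leq\cQ$ if $\cQ$ is obtained from $\cP$ by successive cuts. The group $G$ acts on decompositions by composition. For $g\in G$, let $[g]$ be the decomposition with the one cell $g\Aff$.

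If $\cP$ and $\cQ$ have a common lower bound, the non-empty intersections of their cells form a decomposition $\cP\vee\cQ$. It is reached from either one by making the cuts of the other. It is their least upper bound, since joining it with any upper bound $\mathcal R$ gives $\mathcal R$.

Say that $g\in G$ has \emph{type} $(P,D)$ if $[1]$ and $[g^{-1}]$ have a common upper bound with at most $P$ cells, each with a chart $f$ such that $f$ and $gf$ have depth at most $D$. Then $g$ has depth at most $2D$, and $g^{-1}$ also has type $(P,D)$. Taking joins shows that a product of elements of types $(P,D)$ and $(P',D')$ has type $(PP',C(D+D'))$. When $n=1$, a join has at most $P+P'$ cells, so an element of word length $L\geq1$ has type $(CL,CL)$.

A decomposition above $[1]$ can be read as a decision tree which asks for the values of affine functions. Suppose that $g$ is affine on each leaf of one such tree, and $g^{-1}$ on each leaf of another. Cut the leaves of the first by the pullbacks of the questions in the second. The image of the result under $g$ is obtained in the same way from the second tree. So the result is a common upper bound for $[1]$ and $[g^{-1}]$. In particular every element has a type. Put
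\begin{align*}
\kappa(g)&=\min\{K\mid g\text{ has type }(K,K)\},\\
\ell(g)&=\min\Big\{\sum\kappa(s_i)\ \Big|\ g=s_m\cdots s_1\Big\}.
\end{align*}

\subsection{Tame maps and registers}

A family $g$ is \emph{tame} if $\kappa(g)$ is moderate. Tame families form a group. In the space $\Gt$, we declare $g$ moderate if $\ell(g)$ is, and $g$ close to $g'$ if $g'g^{-1}$ is tame. The identity $\Gw\to\Gt$ is controlled, as is conjugation of $\Gt$ by a tame element.

By the preceding discussion, $g$ is tame exactly when $g$ and $g^{-1}$ are given by decision trees with moderately many leaves, all affine data having moderate depth. We use this description to define tame subsets of $X$ (unions of leaves) and tame bijections between them. Affine subspaces of moderate depth are tame. Tameness survives a bounded number of Boolean operations, restrictions, compositions and gluings. Any two non-empty tame sets are related by a tame bijection: cut until they have equally many cells, and match the cells. Hence a tame bijection between proper subsets of $X$ extends to a tame element of $G$.

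Now suppose $n\geq2$. A \emph{register} $E$ is a disjoint union of moderately many vector spaces $\F^k$ of moderate dimension, called its \emph{summands}. We identify $X\times E$ with $X$ by sending $(x,\xi)$ to $w\xi x$, where the word $w$ names the summand of $\xi$ in a complete prefix code. This gives a copy $G(E)$ of $\Gt$ acting on $X\times E$. Note that $s\times1$ is tame whenever $s$ is.

Let $\Lambda(E)\leq G(E)$ be the subgroup which leaves the $X$-coordinate unchanged. Its elements permute the register in a way that may depend on $x$. We make it a space just as we did $\Gt$, except that $\ell$ is computed from factorizations \emph{inside} $\Lambda(E)$.

An \emph{enlargement} is an injection $E\to E'$ whose product with the identity of $X$ is tame. Extension by the identity then gives controlled homomorphisms $\Lambda(E)\to\Lambda(E')$ and $G(E)\to G(E')$. Any enlargement of $E$ can be enlarged further to the inclusion $E\subset E\sqcup\F^k$, for all sufficiently large moderate $k$.

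\section{Some Fillings in $nV$}

We show that, for $n\geq 2$, the map $H_j(\Gw)\to H_j(\Gt)$ is injective when $j\leq n-2$, and that its target is always zero. In Lemmas \ref{affine}, \ref{cells} and \ref{depth}, all chains are ordinary and all equalities are exact.

\subsection{Affine maps}

Let $n\geq2$. Let $A_t$ be the group of affine bijections of $\F^t\times X\cong X$ which leave the first factor unchanged. For $a\in\N^n$, let $K_t(a)\subset A_t$ be the set of elements of the form
\[
(u,wx)\mapsto(u,A(u,w)x),\qquad |w|=a.
\]
The next lemma is where $n$ enters the upper bound. Its proof adapts Brown's treatment of Houghton's groups \cite{Brown}, with bits moved in large blocks. The device of using only logarithmically many steps of constant cost also appears in \cite{Weis}.

\begin{lemma}\label{affine}
Given $t$ and $r$, there are $r'$ and $C$ with the following property. For every $a$ and every $j\leq n-2$, each $j$-cycle $z$ of scale $r$ in $K_t(a)$ bounds a chain in $K_t(a)$ of scale $r'$ and norm at most $(2+\sum a_i)^C\|z\|$.
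\end{lemma}

\begin{proof}
Let $\Phi$ be the space of affine functions of $(u,w)$, and $\Pi$ the subspace of functions of $u$. A \emph{stacking} consists of a subspace $U$ with $\Pi\subseteq U\subseteq\Phi$, and $n$ lists whose entries together form a basis of a complement of $U$. Its \emph{level} is $\dim U/\Pi$. To \emph{pop} a list is to delete its first entry and adjoin that entry to $U$. Listing the output bits of $A$ identifies $K=K_t(a)$ with the stackings of level zero.

Let the \emph{distance} between $g,g'\in K$ be the least level of a stacking to which both pop. It is at most $\sum a_i$. If it is $\delta$, then $g'g^{-1}$ has depth at most $\delta+t$. Conversely, if $g'g^{-1}$ has depth at most $r$, then both $(r,\ldots,r)$ and the tuple of list lengths of $g$ are windows for it. So is their coordinatewise minimum, and the distance is at most $nr$. We may therefore use distance in place of depth.

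For $b\geq1$, form a cube complex $Y_b$. Its vertices are the stackings whose list lengths are all divisible by $b$. A vertex and a set of its non-empty lists span a cube, obtained by popping $b$ entries from some of those lists. Each cube has one vertex of greatest level, its \emph{top}.

\emph{Links.} The cubes with a given top form its descending link. If the top has subspace $U$, a vertex of this link is a triple $(i,B,U')$. Here $i\in\{1,\ldots,n\}$ is a \emph{colour}, $\Pi\subseteq U'\subset U$, and the $b$-tuple $B$ is a basis of a complement of $U'$ in $U$. Call two triples compatible if the tuple of each lies in the subspace of the other. The simplices are the sets of pairwise compatible triples of distinct colours.

Given $m$ triples $(i_l,B_l,U_l)$, there is a triple of any colour compatible with them all, provided the level is at least $(2m+1)b$. Indeed, choose $B$ in $\bigcap U_l$, independent modulo $\Pi+\sum\langle B_l\rangle$, and then choose a complement $U'$ containing the latter space.

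Consider a cycle of dimension at most $n-2$ in the link, involving $m$ vertices. If the level is at least $2(m+n)b$, we can choose $v_1,\ldots,v_n$, one of each colour, compatible with those vertices and with each other. Each face $\sigma$ of the cycle misses some colour $i$, so $\sigma\cup\{v_1,\ldots,v_n\}$ spans a cone with apex $v_i$. Using these cones as carriers, the cycle is homologous to its image in the simplex $\{v_1,\ldots,v_n\}$ under the colouring. Thus it bounds in a subcomplex on $m+n$ vertices.

Apply this inductively to the cycles $\sigma-s\partial\sigma$, each of which involves boundedly many vertices. We obtain a constant $L\geq3n$, depending only on $n$, such that every descending link above level $Lb$ has a chain contraction $s$ of bounded norm in degrees at most $n-2$.

\emph{Halving.} Suppose the simplices of $z$ have diameter at most $b$, and $z=\partial c$, where those of $c$ have diameter at most $2Lb$. We find a filling by simplices of diameter at most $Lb$, of norm at most $C(\|c\|+\|z\|)$.

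Let $\sigma$ be a simplex of diameter $\delta\leq2Lb$, and let $h_i$ be the least length of the $i$th list among its vertices. Pop that list to the largest multiple of $b$ not exceeding $\max(0,h_i-\delta)$, for each $i$. All vertices of $\sigma$ give the same stacking $v(\sigma)$, of level at most $n(2\delta+b)$. If $\sigma'$ is a face of $\sigma$, then $v(\sigma')$ pops to $v(\sigma)$.

Take as carrier the subcomplex of $Y_b$ spanned by the vertices lying between a vertex of $\sigma$ and $v(\sigma)$. It has boundedly many cells. It collapses to $v(\sigma)$ on removing vertices in order of increasing level, since each is then a corner of just one maximal cube. We obtain a chain map $f$ to $Y_b$ of bounded norm. The cycle $fz$ lies in levels at most $3nb$, and $fc$ in levels at most $n(4L+1)b$.

Suppose the greatest level in $fc$ exceeds $Lb$. At each vertex of that level, the cubes of $fc$ with that top give a $j$-cycle in the descending link. Fill it there, and subtract the boundary of the corresponding cubical chain. This removes the level and multiplies the norm by at most a constant. All levels are congruent modulo $b$, so boundedly many repetitions give a filling of $fz$ in levels at most $Lb$.

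For each vertex of $Y_b$, choose an element of $K$ which pops to it. Triangulating cubes gives a chain map $\gamma$ back to $K$. The elements chosen for a cube all pop to its top, so we have filled $\gamma fz$ by simplices of diameter at most $Lb$. Finally, the set of elements of $K$ which pop to $v(\sigma)$ carries both $\sigma$ and $\gamma f\sigma$. Coning in these sets gives a homology from $z$ to $\gamma fz$ of norm at most $C\|z\|$, with simplices of diameter at most $3nb$.

To prove the lemma, start with a cone on $z$ and halve $O(\log(2+\sum a_i))$ times.
\end{proof}

The lemma also holds for products of boundedly many sets $K_t(a)$. Indeed, it provides chain contractions of the factors in degrees at most $n-2$, with polynomial norm and bounded scale. These combine by the Eilenberg--Zilber maps as in Lemma \ref{additive}.

\subsection{Subdividing tame simplices}

Fix a top degree $d\geq1$ and a scale $r$. Let $B(P,D)$ be the complex of simplices in $G$, of dimension at most $d$, in which every $g_ig_j^{-1}$ has type $(P,D)$. We always take $P,D\geq P_0$, where $P_0\geq2$ is such that all elements of depth at most $r$ have type $(P_0,P_0)$. The group $G$ acts freely on $B(P,D)$ on the right.

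A \emph{reduction of cost $M$} is an equivariant chain map $R$ from $B(P,D)$ to the chains in $G$ such that
\begin{itemize}
\item $R$ fixes the simplices of scale $r$, and
\item $\|R\sigma\|\leq M$, and $\ell(gg_0^{-1})\leq M$ for all vertices $g$ of $R\sigma$ and $g_0$ of $\sigma$.
\end{itemize}
The first condition is easily arranged. In the constructions below, make the choices for simplices of scale $r$ once and for all, independently of $P$ and $D$. These simplices form finitely many orbits. On them, choose an equivariant homotopy $h$ with $1-R=\partial h+h\partial$. Extend $h$ by zero and replace $R$ by $R+\partial h+h\partial$. This changes only the constants, so we will not mention the condition again.

For each $s$ of type $(P,D)$, choose a decomposition $\cP_s$ witnessing this, with $\cP_1=[1]$. For $\sigma=(g_0,\ldots,g_p)$ put
\[
\cP(\sigma)=\bigvee_{i,j}g_j^{-1}\cP_{g_ig_j^{-1}}.
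\]
This join exists: the terms with $j=0$ have a common lower bound, and their join lies above every $[g_i^{-1}]$. It has at most $P^{(d+1)^2}$ cells, it increases with $\sigma$, and $\cP(\sigma u)=u^{-1}\cP(\sigma)$.

The cells of $g_i\cP(\sigma)$ depend only on the first $CD$ bits of each coordinate. Hence every cell of a decomposition between $[g_i^{-1}]$ and $\cP(\sigma)$ has a chart $f$ for which $g_0f$ has depth at most $CD$. We always choose such charts.

Barycentric subdivision replaces $\sigma$ by a signed sum of \emph{flags} $(\sigma_0,\ldots,\sigma_p)$ of increasing subtuples. It is an equivariant chain map of bounded norm, and $G$ acts freely on flags. The first step of the next proof is a quantitative form of Stein's passage to elementary intervals \cite{Stein}, which is used for $nV$ in \cite{FMWZ}.

\begin{lemma}\label{cells}
For any $n\geq1$ and any $d$, there is a reduction
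\[
B(P,D)\to B\big(C\log P,\ C(D+\log P)\big)
\]
of cost at most $(PD)^C$ and norm at most $P^C$.
\end{lemma}

\begin{proof}
A \emph{marking} $v=(f_l)_{l\in L}$ is a set of charts, labelled by a finite set $L\subset\N$, whose cells form a decomposition $\bar v$. The group acts freely on markings by $v\cdot u=(u^{-1}f_l)_{l\in L}$. We compose barycentric subdivision with three equivariant chain maps.

\emph{First map.} Consider tuples $(v_0,\ldots,v_p)$ with $\bar v_0\leq\cdots\leq\bar v_p$. The \emph{width} of such a tuple is the greatest number of cells of $\bar v_p$ in one cell of $\bar v_0$. We send a flag $(\sigma_0,\ldots,\sigma_p)$ to a chain of tuples of width at most $2^p$. The carrier is the set of markings with $\cP(\sigma_0)\leq\bar v\leq\cP(\sigma_p)$.

To fill a cycle there, choose
\[
\cP(\sigma_0)=\cQ_0\leq\cdots\leq\cQ_m=\cP(\sigma_p),\qquad 1\leq m\leq P^C,
\]
with at most one cut at each step. Let $\psi_0$ be the identity. For $i\geq1$, let $\psi_i(v)$ be a marking of $\bar v\vee\cQ_i$ which depends only on that decomposition. All chosen markings are labelled by initial segments of $\N$. The maps $\psi_i$ preserve order and do not increase width. The prism from $\psi_i$ to $\psi_{i+1}$ at most doubles width. Since $\psi_m$ is constant, these prisms, with a chain on a single vertex, give a filling. The norm grows by a factor at most $P^C$.

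\emph{Second map.} Two markings \emph{agree} at a label if both omit it or both give it the same chart. We send a tuple $(v_0,\ldots,v_p)$ of width at most $2^d$ to a chain in which any two vertices of a simplex disagree at boundedly many labels. On vertices the map is the identity. The carrier consists of the markings $v$ with $\bar v_0\leq\bar v\leq\bar v_p$ whose charts all occur among those of the $v_i$.

To fill a cycle there, give the charts of $v_p$ the first labels exceeding all those in use. List the cells $Q_1,\ldots,Q_m$ of $\bar v_0$. Let $\chi_i(v)$ be obtained by replacing the charts of $v$ in $Q_1\cup\cdots\cup Q_i$ by those of $v_p$, with their new labels. The map $\chi_i$ creates no new disagreements, and $\chi_i(v)$ and $\chi_{i+1}(v)$ disagree at no more than $2^{d+1}$ labels. As $\chi_0$ is the identity and $\chi_m$ is constant, prisms again give a filling. Norms and labels remain at most $P^C$.

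\emph{Third map.} For a finite non-empty $L\subset\N$, define a complete prefix code $(w^L_l)_{l\in L}$ recursively. A single label gets the empty word. Otherwise, split $L$ by the most significant binary digit on which its members do not all agree, and put $0$ and $1$ in front of the codes of the two parts. If $L\subset[0,2^a)$, all the words have length at most $a$. If a dyadic interval of integers $J$ meets $L$, there is a word $w_J^L$ with $w_l^L=w_J^Lw_l^{L\cap J}$ for all $l\in L\cap J$.

Send the marking $v$ to the element $g(v)\in G$ defined by $g(v)f_l=e_{w_l^L}$ for $l\in L$. Then $\bar v$ lies above $[g(v)^{-1}]$, as well as above some $[g_i^{-1}]$. This gives $\kappa(g(v)g_0^{-1})\leq(PD)^C$.

Let $v,v'$, with label sets $L,L'$, be vertices of one simplex produced by the second map from $(v_0,\ldots,v_p)$. Take $a\leq C\log P$. The labels in $[0,2^a)$ at which they agree form a disjoint union of at most $Ca$ dyadic intervals $J$. For each $J$ which meets $L$,
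\[
g(v)^{-1}e_{w_J^L}=g(v')^{-1}e_{w_J^{L'}}.
\]
Take the cells of these charts, together with the boundedly many cells of $\bar v_p$ covering the rest of $X$. They form a common upper bound for $[g(v)^{-1}]$ and $[g(v')^{-1}]$. Hence $g(v')g(v)^{-1}$ has type $(C\log P,C(D+\log P))$.
\end{proof}

Once the number of cells is bounded, we can fill inside stabilizers. For general results of this kind, see Sauer and Weis \cite{SW}.

\begin{lemma}\label{depth}
Let $n\geq2$ and $d=n-1$, and fix $P$. There are $r'$ and $C$ such that, for every $D$, the complex $B(P,D)$ has a reduction of cost at most $D^C$ to chains of scale $r'$.
\end{lemma}

\begin{proof}
A \emph{tower} is a non-empty totally ordered set of decompositions, each with at most $m=P^{(d+1)^2}$ cells. A flag $\varphi=(\sigma_0,\ldots,\sigma_p)$ gives the tower $\tau(\varphi)=\{\cP(\sigma_i)\}$.

Let $Q$ be a cell of the least member of a tower. Let $\Pi_Q$ be the span of those affine functions on $Q$ which are constant on some cell of the greatest member inside $Q$. Its dimension is at most $m^2+1$. Call the tower \emph{standard} if its least member consists of the cells of $e_w$, for $w$ in a complete prefix code, and if in these charts each $\Pi_Q$ is spanned by $1$ and the first $t_Q$ bits of the first coordinate, for some $t_Q$.

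There are finitely many standard towers. The stabilizer of one permutes the cells $Q$ and the finite spaces $\Pi_Q$, so it contains $\prod_QA_{t_Q}$ with finite index. Any tower can be made standard by choosing suitable charts for its cells $Q$. If it comes from a simplex with a vertex $g_0$, this is achieved by an element $g_*$ such that $g_*g_0^{-1}$ has type $(C,CD)$, since only the first $CD$ bits of each coordinate are involved.

For a tower $\tau$, put
\[
K_\tau=\{g\in G\mid g\tau\text{ is contained in a standard tower}\}.
\]
These sets are equivariant and decrease as $\tau$ grows. Subdivide $B(P,D)$ barycentrically twice, and give the simplex $(\varphi_0,\ldots,\varphi_p)$ the carrier $K_{\tau(\varphi_0)}$, where $\varphi_0$ is the smallest flag. This contains the carriers of the faces. Send each vertex to an element $g_*$ as above.

Inductively, we must fill a cycle in $K_\tau$ of dimension at most $n-2$, bounded scale and norm at most $D^C$, whose vertices $g$ have $gg_0^{-1}$ of type $(C,CD)$. Let $g_*\tau$ be standard and let $H=\prod A_{t_Q}$ be the corresponding group. Then
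\[
Hg_*\subseteq K_\tau\subseteq FHg_*
\]
for a finite set $F$ independent of $\tau$ and $D$. A prism of bounded scale moves the cycle into $Hg_*$. By the bound on depth, it then lies in $\big(\prod K_{t_Q}(a)\big)g_*$ with $a=(CD,\ldots,CD)$. Lemma \ref{affine} fills it there, and the new vertices satisfy a bound of the same form.
\end{proof}

\begin{lemma}\label{compare}
If $n=1$, then $H_j(\Gw)=0$ for all $j$. If $n\geq2$, then $\Gw$ and $\Gt$ have the same moderate families, and $H_j(\Gw)\to H_j(\Gt)$ is injective for $j\leq n-2$.
\end{lemma}

\begin{proof}
Take $d=n-1$ if $n\geq2$, and $d=j+1$ if $n=1$. Choose $P_*$ so that the quantity $C\log P$ of Lemma \ref{cells} is at most $\sqrt P$ for $P>P_*$. Starting from $B(K,K)$, apply that lemma until $P\leq P_*$. This takes $O(1+\log\log K)$ steps, and the successive values of $P$ to which it is applied have product at most $K^2$. So the norm of the composite is polynomial in $K$. So are the depths, and the sum of the distances, measured by $\ell$, through which vertices move.

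If $n=1$, the scale is now bounded, since a binary tree with at most $P_*$ leaves has bounded height. If $n\geq2$, apply Lemma \ref{depth}. Either way, we get a reduction $\rho$ of $B(K,K)$, of cost at most $K^C$, to chains whose scale is independent of $K$.

If $\kappa(g)\leq K$, then $\rho(1,g)$ has boundary $(g)-(1)$. Pairing with the word length function gives $|g|\leq CK^C$. Thus $|g|$ is polynomially bounded by $\ell(g)$, and clearly $\ell(g)\leq C|g|$.

Now let $z$ be a $j$-cycle of scale $r$ in $\Gw$, with $j<d$, and suppose $z=\partial c+e$ in $\Gt$, with $e$ negligible. All three chains lie in $B(K,K)$ for some moderate $K$. Then $z=\partial\rho c+\rho e$, so $z$ bounds in $\Gw$. When $n=1$, every moderate element is tame, so a cone on $z$ serves as $c$.
\end{proof}

\subsection{Permutations of a register}

For the rest of this section, $n\geq2$. The next proof exploits the fact that the content of a register can be copied. Its commutator calculation is modelled on the Steinberg relations for $4\times4$ elementary matrices.

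\begin{lemma}\label{register}
Every cycle in $\Lambda(E)$ bounds after an enlargement of $E$.
\end{lemma}

\begin{proof}
We induct on the degree $j$. In degree zero, join each vertex to $1$ through the partial products of a factorization. Let $z$ be a $j$-cycle with $j\geq1$. The proof of Lemma \ref{additive} uses finitely many families of fillings of lower degree, so $z$ becomes additive after an enlargement.

We claim that \emph{if $e,e':E\to Z$ are enlargements with disjoint images, then $ez\sim e'z$ after enlarging $Z$.} Enlarge $E$ to a vector space $\Omega$ in which $z$ is additive, and enlarge $Z$ so that $e$ and $e'$ extend to $\Omega$ with disjoint images. Adjoin to $Z$ one more summand $\Omega^4\times\F$, with coordinates $(\xi,\xi',\eta,\eta',t)$. The group $\Gamma$ of tame families in $\Lambda(Z)$ acts by conjugation on the real vector space $M=H_j(\Lambda(Z))$.

Letting $\Lambda(\Omega)$ act on the coordinate $\xi$, or on $\xi'$, sends $z$ to classes $m_1,m_2\in M$. By \eqref{add}, the diagonal action on both coordinates gives $m=m_1+m_2$. Let $\delta$ be $1$ if $\xi=\xi'$ and $0$ otherwise. Consider the tame involutions
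\begin{align*}
u_1&:\eta\mapsto\eta+t\xi, & u_2&:t\mapsto t+\delta,\\
u_3&:\eta\mapsto\eta+\delta\eta', & u_4&:\eta'\mapsto\eta'+\xi'.
\end{align*}
Each of $u_1,u_2$ commutes with each of $u_3,u_4$. Since $\delta\xi=\delta\xi'$, the commutators $[u_1,u_2]$ and $[u_3,u_4]$ are the same involution $u:\eta\mapsto\eta+\delta\xi$. Also, $u_1$ fixes $m_2$, $u_4$ fixes $m_1$, and $u_2,u_3$ fix $m$, because they commute with the corresponding actions.

Work in $M\rtimes\Gamma$, and put $\tilde u_1=mu_1m^{-1}=m_1u_1m_1^{-1}$. By the first expression $\tilde u_1$ commutes with $u_3$, and by the second with $u_4$. Therefore $mum^{-1}=[\tilde u_1,u_2]$ commutes with $[u_3,u_4]=u$. The product of these commuting involutions is the element $m-u\cdot m$ of $M$. As $M$ has no torsion, $u\cdot m=m$.

The subspace $T=\{\xi=\xi',\ \eta'=0,\ t=0\}$ is preserved by $u$ and by the diagonal action. Split both into their parts on and off $T$, so that $u=u_Tu'$ and $m=\mu_1+m'$. Elements with disjoint supports commute, whence
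\[
0=(u-1)m=(u_T-1)\mu_1+(u'-1)m'.
\]
The involution $u_T$ negates the first term and fixes the second. So $u_T\mu_1=\mu_1$.

Identify $T$ with $\Omega^2$ by the coordinates $(\xi,\eta)$. Then $\mu_1$ comes from the action on the first factor, and $u_T(\xi,\eta)=(\xi,\eta+\xi)$. Let $\mu_2$ come from the action on the second factor, and $\mu$ from the action on the diagonal $\Delta\subset T$ alone. Split the action on the first factor into its parts on and off $\Omega\times\{0\}$, and conjugate by $u_T$. This gives the first of the equations
\[
\mu_1=\mu+r_1,\qquad\mu_2=\mu+r_2,\qquad\mu_1+\mu_2=\mu+r_3,
\]
in which each $r_i$ comes from an action supported on $T\setminus\Delta$. The second follows by exchanging the factors. The third follows by splitting the action on both factors into its parts on and off $\Delta$.

Thus $\mu=r_3-r_1-r_2$. This class is fixed by the involution exchanging $\Delta$ with $e(\Omega)$, so it is the class of $ez$. It is likewise the class of $e'z$, and the claim follows.

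Finally, recall the parameter $N$ of the index set. For $0\leq l\leq N$, let $z_l$ be the image of $z$ under $g\mapsto g\times1$ on $E\times\F^l\subseteq E\times\F^N$. These form one cycle over a larger index set. By \eqref{add} and the claim, $z_{l+1}\sim2z_l$ uniformly in $l$, after one enlargement. Adding these relations with weights $2^{-l-1}$ gives $z\sim2^{-N}z_N$, which is negligible.
\end{proof}

To recognize moderate elements of $\Lambda(E)$ we use Bennett's method of reversible computation \cite{Bennett}. A \emph{small circuit} is a Boolean circuit of moderate size which reads the register and a moderately long prefix of $x$.

\begin{lemma}\label{circuit}
Let $A$ be a union of summands of $E$, and let $u:X\times A\to X\times E$ be an injection leaving the $X$-coordinate unchanged. If $u$ and a left inverse of $u$ are computed by small circuits, then $u$ extends to a moderate element of $\Lambda(E\sqcup\F^k)$ for some moderate $k$.
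\end{lemma}

\begin{proof}
Encode $E$ by strings of a common length. A tame involution exchanges each $\xi\in E$ with a string $(\xi,0,0)\in\F^k$, where the first two blocks have that length. Given a small circuit for $f$, write the values of its gates one by one into the third block, add the output to the second block, and undo the writing. This sends $(\xi,\eta,0)$ to $(\xi,\eta+f(x,\xi),0)$. Each step adds to one bit a function of at most two other bits, so it is tame.

Doing this for $u$, and then for its left inverse with the first two blocks reversed, gives
\[
(\xi,0,0)\mapsto(\xi,u_x\xi,0)\mapsto(0,u_x\xi,0).
\]
Exchange the first two blocks and apply the initial involution again.
\end{proof}

\subsection{Tame fillings}

The next lemma says that multiplying the vertices of a cycle by permutations of a register does not change its class.

\begin{lemma}\label{fibre}
Let $z$ be a $j$-cycle in $\Gt$, let $F:\Gt\to G(E)$ be a controlled homomorphism, and let $\pi:G\to G$ be the identity or the trivial homomorphism. Let $E_0\subseteq\cdots\subseteq E_j$ be unions of summands of $E$. Assume the following.
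\begin{enumerate}
\item If $g,g'$ are vertices of a simplex of $z$, $s=g'g^{-1}$ and $p<j$, then $F(s)$ maps $\{x\}\times E_p$ into $\{\pi(s)x\}\times E_{p+1}$ for all $x$.
\item For the vertices $g$ of $z$ we have elements $\nu(g)\in\Lambda(E_0)$ which become moderate after an enlargement of $E_0$, and the map $F'(g)=\nu(g)F(g)$ is controlled.
\end{enumerate}
Extend $F(g)$ and $F'(g)$ to $X\times\F^k$ as $\pi(g)\times1$. Then $Fz\sim F'z$ in $G(E\sqcup\F^k)$ for all sufficiently large moderate $k$.
\end{lemma}

\begin{proof}
We build a chain homotopy $h$ on the faces of $z$. For a $p$-simplex $\sigma=(g_0,\ldots,g_p)$, the vertices of $h\sigma$ will have the form $\lambda F(g_i)$, with $\lambda$ moderate in $\Lambda(E_p\sqcup\F^k)$. Chains with such vertices remain chains, satisfying the same equations, when $k$ is increased. This is because $\lambda F(g)$ determines $\pi(g)$, and acts as $\pi(g)\times1$ on the added part.

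We must fill the cycle $y=F'\sigma-F\sigma-h\partial\sigma$. If $p=0$, it already lies in $\Lambda(E_0\sqcup\F^k)F(g_0)$. If $p\geq1$, its vertices are of the form $\lambda F(g_i)$ with $\lambda\in\Lambda(E_{p-1}\sqcup\F^k)$. Put $s=g_0g_i^{-1}$, and replace this vertex by the close vertex
\[
F(s)\lambda F(g_i)=\big(F(s)\lambda F(s)^{-1}\big)F(g_0).
\]
By (1), conjugation by $F(s)$ sends each tame factor of $\lambda$ to a tame element of $\Lambda(E_p\sqcup\F^k)$. So a prism moves $y$ to the right translate by $F(g_0)$ of a cycle in that space. Lemma \ref{register} fills this cycle after an increase of $k$. Only one increase is needed for each $p$.
\end{proof}

The idea now is to keep count of how many bits an element adds to each coordinate. With such counters attached, the element acts, away from their extreme values, as a permutation of a register.

\begin{lemma}\label{tame}
If $n\geq2$, then $H_j(\Gt)=0$ for all $j$.
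\end{lemma}

\begin{proof}
Degree zero is handled as in Lemma \ref{register}. Let $j\geq1$. By induction, all $j$-cycles are additive. For a tame injection $e:X\to X$, let $\hat e$ be the homomorphism sending $g$ to $ege^{-1}$, extended by the identity.

We claim that \emph{$\hat ez\sim\hat e'z$ for every $j$-cycle $z$, whenever $e,e'$ have disjoint images which do not cover $X$.} Any two such pairs differ by a tame element, so it suffices to prove this for one pair, which may depend on $z$.

Let $D\geq1$ be a moderate bound for the depths of all $g$ and $g'g^{-1}$, where $g,g'$ are vertices of $z$. Put $q=(2j+4)D+1$ and $T=\{0,\ldots,q-1\}^n=(\Z/q)^n$. Let $h_0\in T$ have all entries $(j+2)D$. Let $E=T^+\sqcup T^-\sqcup T^0$ be three copies of $T$, regarded as a register with one-point summands.

If $g$ replaces the prefix $w$ by $w'$ near $x$, put $\sh(g,x)=|w'|-|w|\in\Z^n$. This is a cocycle. Define homomorphisms $\alpha,\theta:G\to G(E)$, both trivial on $X\times T^0$, by
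\begin{align*}
\alpha(g)(x,h^\pm)&=(gx,h^\pm),\\
\theta(g)(x,h^\pm)&=\big(gx,(h\pm\sh(g,x))^\pm\big).
\end{align*}
Both are controlled, since $\sh(s,\cdot)$ is constant on each leaf of a decision tree for $s$. By Lemma \ref{compare}, a moderate $g$ is a product of moderately many generators. So $\sh(g,x)$, and the effect of $g^{\pm1}$ on prefixes, are computed by small circuits.

Let $u$ add $\sh(g,g^{-1}x)$ to the counter on $T^+$ and act trivially elsewhere, and let $t$ exchange $T^+$ with $T^-$. Then $\theta(g)\alpha(g)^{-1}=utu^{-1}t$. This is unchanged if $u$ is replaced by the extension given by Lemma \ref{circuit}, so it is moderate after an enlargement. Apply Lemma \ref{fibre} with $F=\alpha$, $\pi$ the identity, and all $E_p=E$. By \eqref{add}, we can cancel the common action on $X\times\F^k$. We get
\begin{equation}\label{untwist}
\alpha z\sim\theta z\quad\text{in }G(E\sqcup\F^k),
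\end{equation}
where $\alpha$ and $\theta$ are now extended by the identity.

Next let $W$ be the register of all tuples of words $w$ with $|w|\in T$. It has one summand for each $h\in T$. The map
\[
X\times W\to X\times T,\qquad(x,w)\mapsto(wx,|w|),
\]
is a tame bijection. Use it to identify $G(E)$ with $G(W^+\sqcup W^-\sqcup W^0)$. Suppose $g$ has depth at most $D$, and all entries of $|w|$ lie in $[D,q-D)$. Then $g(wx)=w'x$ for some $w'\in W$ independent of $x$, and
\begin{equation}\label{buffer}
\theta(g)(x,w^+)=(x,(w')^+).
\end{equation}

Let $E_p$ consist of the summands of $W^+$ and $W^0$ with $\|h-h_0\|_\infty\leq(p+1)D$. By \eqref{buffer}, condition (1) of Lemma \ref{fibre} holds for $F=\theta$ and trivial $\pi$. Let $\tau$ exchange the summands $h_0$ of $W^+$ and $W^0$, and put
\[
\nu(g)=\tau\cdot\theta(g)\tau\theta(g)^{-1}.
\]
By \eqref{buffer} and Lemma \ref{circuit}, the restriction of $\theta(g)$ to the support of $\tau$ extends to a moderate $\tilde u\in\Lambda(E_0\sqcup\F^k)$. Then $\nu(g)=\tau\tilde u\tau\tilde u^{-1}$, so condition (2) holds. Thus conjugation by $\tau$ fixes the class of $\theta z$. By \eqref{untwist}, it fixes that of $\alpha z$.

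Return to the coordinates $X\times E$, and let $e,e'$ be the inclusions of $X\times\{h_0^+\}$ and $X\times\{h_0^0\}$. We have $\alpha=\hat e\cdot\alpha'$ and $\tau\alpha\tau=\hat e'\cdot\alpha'$, where $\alpha'$ is supported off both images. Now \eqref{add} proves the claim.

Let $\phi=\hat e_0\cdot\hat e_1$. The homomorphisms $\phi^l$, for $l\leq N$, are the maps $g\mapsto g\times1$ on $X\times\F^l$, so they are uniformly controlled. Put $z_l=\phi^lz$. By \eqref{add} and the claim, uniformly in $l$,
\[
\hat e_0z_{l+1}\sim\hat e_{00}z_l+\hat e_{01}z_l\sim2\hat e_{10}z_l\sim2\hat e_0z_l.
\]
Hence $\hat e_0z\sim2^{-N}\hat e_0z_N\sim0$. Conjugating, $\hat ez\sim0$ for every $j$-cycle $z$ and every non-surjective tame injection $e$.

It remains to move an arbitrary cycle $z$ into this form. Let $K$ be a moderate bound for $\ell$ on its vertices. Let $U=wX$, where all entries of $|w|$ are $2K+1$. Any $g$ with $\ell(g)\leq K$ has depth at most $2K$, so it maps $U$ onto a proper rectangle by one prefix replacement. Extend $g|_U$ to a tame element $t_g$, with $t_1=1$, and put $f(g)=t_g^{-1}g$.

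The map $f$ is close to the identity, and $f(g)$ fixes $U$ pointwise. Applying $f$ to the partial products of a shortest factorization of $g$ writes $f(g)$ as a product of moderately many tame elements fixing $U$ pointwise. So if $e:X\to X\setminus U$ is a tame bijection, then $fz=\hat ez'$ for a cycle $z'$ in $\Gt$. We conclude that $z\sim\hat ez'\sim0$.
\end{proof}

\section{Conclusion}

Lemmas \ref{compare} and \ref{tame} show that $H_j(\Gw)=0$ for $j\leq n-2$. We now show that this range is sharp, and deduce Theorem \ref{main}.

\subsection{A cycle which does not bound}

The cocycle below is a product of $n$ cocycles, one for each coordinate. Each comes from a set which is almost invariant under $V$, as in Farley's work \cite{Farley}.

\begin{lemma}\label{lower}
If $n\geq2$, then $H_{n-1}(\Gw)\neq0$.
\end{lemma}

\begin{proof}
Use the index set of integers $k\geq2$, with $N=k$. Let $f_i\in G$ flip the $(k+1)$st bit of the $i$th coordinate. For a vertex $\varepsilon$ of the cube $[0,1]^n$, put $f^\varepsilon=\prod f_i^{\varepsilon_i}$.

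Consider a proper face of the cube, with set of directions $J$ and a vertex $\varepsilon$. Give it the carrier $K_0(a_J)f^\varepsilon$, where $a_J$ has entries $k+1$ on $J$ and $0$ elsewhere. This does not depend on the choice of $\varepsilon$, and it contains the carriers of smaller faces. The boundary of a proper face has dimension at most $n-2$. So Lemma \ref{affine} gives a chain map from the boundary of the cube to $G$, with these carriers, of bounded scale and moderate norm. Let $z$ be the image of the fundamental cycle. Its vertices are tame, so by Lemma \ref{compare} it is an $(n-1)$-cycle in $\Gw$.

Fix $y\in\F^\N$ which is not eventually periodic, and let $H$ be the set of all sequences $wy$ with $w$ a finite word. If $y'$ is $y$ with its first bit flipped, then no sequence $wy'$ lies in $H$. Define $b:X\to\{0,1\}^n$ by letting $b_i(x)=0$ exactly when $x_i\in H$. Put
\[
S=\{(w_1y,\ldots,w_ny)\mid\text{each }w_i\text{ has length }k\},
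\]
a set of $2^{nk}$ points. For $x\in S$, let $b_x(g)=b(gx)$.

We have $b_x(f^\varepsilon)=\varepsilon$. Moreover, in a coordinate $i\notin J$, an element of $K_0(a_J)$ can only add a prefix. Therefore $b_x$ maps the carrier of each proper face into the vertex set of that face.

On tuples of points of $\{0,1\}^n$, define a cochain $\beta$ by
\[
\beta(\varepsilon^1,\ldots,\varepsilon^n)=\varepsilon^1_1\prod_{i=2}^n(\varepsilon^i_i-\varepsilon^{i-1}_i).
\]
Its coboundary is
\[
\delta\beta(\varepsilon^0,\ldots,\varepsilon^n)=\prod_{i=1}^n(\varepsilon^i_i-\varepsilon^{i-1}_i).
\]
This vanishes on simplices lying in a proper face, and takes the value $1$ on the standard triangulation of the cube. By carriers, $b_xz$ is homologous to the boundary of that triangulation through simplices lying in proper faces. Hence $\beta(b_xz)=1$ for every $x\in S$.

Now let $\sigma=(g_0,\ldots,g_n)$ have scale $r$, and suppose $\delta\beta(b_x\sigma)\neq0$. For each $i$, exactly one of $(g_{i-1}x)_i$ and $(g_ix)_i$ lies in $H$. That one must be $wy$ with $w$ of length less than $r$, as otherwise the other would lie in $H$ too. This confines $(g_0x)_i$ to a finite set depending only on $r$ and $y$. So at most $C(r)$ points $x$ have $\delta\beta(b_x\sigma)\neq0$.

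If $z=\partial c+e$ with $c$ of scale $r$, summing over $S$ gives
\begin{equation}\label{exp}
2^{nk}\leq C(r)\|c\|+2^{nk}\|e\|.
\end{equation}
This is impossible when $\|c\|$ is moderate and $\|e\|$ is negligible.
\end{proof}

For $n=2$, each side of the square can be taken to be a path of length $O(k)$: move $k$ bits one at a time to the other coordinate, flip the leading bit, and move them back. So \eqref{exp} also shows that the Dehn function of $2V$ is at least exponential.

\subsection{Quasi-isometries}

We can now prove Theorem \ref{main}. Let $m<n$, and suppose that $mV$ and $nV$ are coarsely equivalent.

A countable group is finitely generated exactly when it is connected by steps of bounded length, and coarse equivalences preserve this property. The group $\omega V$ is the increasing union of the proper subgroups $kV$, so it is not finitely generated. Hence $n$ is finite, and the two groups are quasi-isometric.

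If $m=1$, then $H_{n-1}$ vanishes for $mV$ by Lemma \ref{compare}, but not for $nV$ by Lemma \ref{lower}. If $m\geq2$, then $m-1\leq n-2$. So $H_{m-1}$ vanishes for $nV$ by Lemmas \ref{compare} and \ref{tame}, but not for $mV$ by Lemma \ref{lower}. In both cases Lemma \ref{invariance} is contradicted. \qed

\end{document}
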